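\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition*}{Definition}

\begin{document}

\title[Singular solutions of critical equations of real order]{Singular solutions to critical semilinear equations of any real order $2s\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of $(-\Delta)^su=|x|^{-\frac{n+2s}2}g(|x|^{\frac{n-2s}2}u)$ in $\R^n\setminus\{0\}$ for every real $s$ with $1\le s<n/2$ and a class of nonlinearities containing the critical power. If $u$ is singular, then $|x|^{\frac{n-2s}2}u$ is a constant, periodic or homoclinic function of $\ln|x|$, and it is determined up to translation by its infimum. For the critical power this settles all non-integer $s>1$ in all dimensions.
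\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\geq3$, let $s$ be a real number with $1\le s<n/2$, and put
\[
a=\frac{n-2s}2,\qquad b=\frac{n+2s}2,\qquad p=\frac ba .
\]
This paper concerns the positive solutions of
\begin{equation}\label{pde}
(-\Delta)^su=|x|^{-b}\,g(|x|^au)\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
A solution is a function $u\in L^{p+1}_{\rm loc}(\R^n\setminus\{0\})$ which satisfies \eqref{pde} against test functions in $C_0^\infty(\R^n\setminus\{0\})$. If $s\notin\N$, we also require $\int(1+|x|)^{-n-2s}u<\infty$, so that the left side is defined. The main example is $g(t)=t^p$, which gives
\begin{equation}\label{model}
(-\Delta)^su=u^{\frac{n+2s}{n-2s}}\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}

The singular solutions of \eqref{model} were classified for $s=1$ in \cite{CGS} and for $s=2$ by Frank and K\"onig \cite{FK1}. The same authors treated \eqref{pde} with $s=2$ and general $g$ in \cite{FK2}, and it is their theorem that we extend. Very recently K\"onig \cite{K} settled \eqref{model} for all integers $s$; see also \cite{AW} for $s=3$. For $0<s<1$, radial symmetry is proved in \cite{CJSX} and periodic solutions are constructed in \cite{DDGW}. The classification was obtained for $s<1$ close to $1$ in \cite{ADORW}, and for $s=1/2$ by Jin, Liao and Xiong \cite{JLX} and by Bogo \cite{Bo}. A sequel to \cite{JLX}, announced there and reported in \cite{K}, covers all $0<s<1$. For non-integer $s>1$, Jin and Xiong \cite{JX} constructed solutions of large period. To our knowledge, no classification was known for any such $s$.

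Our assumptions on $g$ involve the function
\[
\Theta(z)=4^s\,\frac{\Gamma(\frac{b+z}2)\Gamma(\frac{b-z}2)}{\Gamma(\frac{a+z}2)\Gamma(\frac{a-z}2)}
\]
and the sharp Hardy constant $B=\Theta(0)$. They are
\begin{equation}\label{g1}
\begin{cases}
g\in C^1(\R_+),\quad g>0,\quad \lim_{t\to0}g(t)=0,\\
g(t)/t<g'(t)\le p\,g(t)/t\quad\text{for all }t>0,\\
\beta:=\lim_{t\to0}g'(t)<B,\\
\liminf_{t\to\infty}t^{-q}g(t)>0\quad\text{for some }q>1.
\end{cases}
\end{equation}
For $s=2$ these are exactly the assumptions of \cite{FK2}. If $s\notin\N$ and
\begin{equation}\label{range}
s\le3\qquad\text{or}\qquad n-2s<6\qquad\text{or}\qquad n\le28,
\end{equation}
we assume in addition that $g'$ is locally Lipschitz and
\begin{equation}\label{g2}
|t\,g''(t)|\le(p-1)\,g'(t)\qquad\text{for a.e. }t>0.
\end{equation}
We then call $g$ \emph{admissible}. For every $s$, the functions $g(t)=\beta t+\sum_ic_it^{q_i}$ with $0\le\beta<B$, $c_i>0$ and $1<q_i\le p$ are admissible. They include all the examples in \cite{FK2}. We do not know whether \eqref{g2} can be dropped.

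The first result reduces \eqref{pde} to an equation on the line. Let $K$ be the function on $\R$ with Fourier transform $1/\Theta(i\xi)$, and consider
\begin{equation}\label{line}
v=K*g(v)\qquad\text{in }\R.
\end{equation}

\begin{theorem}[Radial symmetry]\label{T1}
Let $g$ satisfy \eqref{g1} and let $u$ be a positive solution of \eqref{pde}. Assume that $u\notin L^{p+1}(\R^n)$ or that $t^{-p}g(t)$ is strictly decreasing. Then $u(x)=|x|^{-a}v(\ln|x|)$ with a positive solution $v\in C^2(\R)$ of \eqref{line}, and $\partial u/\partial|x|<0$.
\end{theorem}

The second result is the core of the paper. Let $\eps_0>0$ and $\mu\in(0,a]$ be the unique numbers with $g(\eps_0)=B\eps_0$ and $\Theta(\mu)=\beta$.

\begin{theorem}[Classification on the line]\label{T2}
Let $1\le s<n/2$ and let $g$ be admissible. The positive continuous solutions of \eqref{line} are classified by their infimum as follows.
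\begin{enumerate}
\item[(i)] Every such solution has $\inf v\le\eps_0$, with equality only for $v\equiv\eps_0$.
\item[(ii)] For each $\eps\in(0,\eps_0)$ there is, up to translation, exactly one solution $v_\eps$ with infimum $\eps$. It is periodic and has two critical points per minimal period. Both are nondegenerate, and $v_\eps$ is even about each of them.
\item[(iii)] Up to translation there is exactly one solution $v_0$ with infimum $0$. It is symmetric-decreasing, and $v_0=O(e^{-\mu'|t|})$ for all $\mu'<\mu$. If $g(t)-\beta t=O(t^{1+\theta})$ as $t\to0$ for some $\theta>0$, then $e^{\mu|t|}v_0(t)$ has a finite positive limit as $|t|\to\infty$.
\end{enumerate}
\end{theorem}

Setting $v_{\eps_0}\equiv\eps_0$ and combining the two theorems, we obtain the following.

\begin{theorem}[Classification in the punctured space]\label{T3}
Let $1\le s<n/2$, let $g$ be admissible and let $u$ be as in Theorem \ref{T1}. Then
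\[
u(x)=|x|^{-\frac{n-2s}2}\,v_\eps(\ln|x|+T)
\]
for a unique $\eps\in[0,\eps_0]$ and some $T\in\R$. Conversely, all these functions solve \eqref{pde}.
\end{theorem}

For $\eps>0$ the solution is comparable to $|x|^{-a}$. For $\eps=0$, under the last assumption in (iii), it behaves like $|x|^{\mu-a}$ at the origin, so it is bounded exactly when $\beta=0$. A positive solution of \eqref{model} in $L^{p+1}(\R^n)$ is of the form $C(\lambda^2+|x-x_0|^2)^{-a}$, by Lemma \ref{Lint} below and \cite{CLO,Li}. Every other positive solution of \eqref{model} is therefore given by Theorem \ref{T3} with $\eps>0$. Together with the result for $s<1$ mentioned above, which we do not use, this completes the classification for \eqref{model} in the whole range $0<s<n/2$.

As in \cite{FK1,FK2,K}, the main point is that a solution is determined by its value and its derivative at one point. For integer $s$ we quote the required linear statement from \cite{K}. Its proof uses that convolution with $K$ does not increase the number of sign changes, which is false for $s\notin\N$. For $s>1$ one also lacks the second order boundary value problem used in \cite{JLX,Bo}.

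We replace these tools by two arguments. In the range \eqref{range} we use a weighted multiplier and estimate the phase of $\Theta$ on a vertical line. The multiplier is modelled on the monotonicity formulas of \cite{CS,FLS}, and a two-dimensional weighted kernel also appears in \cite{JLX}. Outside \eqref{range} we factorize $K$ and follow nodal intervals around the resulting cycle, in the spirit of the theory of cyclic feedback systems \cite{MPS}. The fractional factors create no zeros as long as successive oscillations grow in a suitable weight. An a priori bound for the nonlinear equation shows that this growth persists under deformations.

Theorem \ref{T1} is proved in Section \ref{S2}. In Section \ref{S3} we derive Theorem \ref{T2} from the linear statement, which is then proved in Sections \ref{S4} and \ref{S5}.

\section{Method of moving planes}\label{S2}

\subsection{Logarithmic coordinates}

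The classical formula for the action of $(-\Delta)^s$ on homogeneous functions gives
\[
(-\Delta)^s\big(|x|^{-a}v(\ln|x|)\big)=|x|^{-b}(Pv)(\ln|x|),\qquad Pe^{zt}=\Theta(z)e^{zt}\quad(|\re z|<b).
\]
On spherical harmonics of degree $l$ the same holds with $a+l$, $b+l$ in place of $a$, $b$ in the definition of $\Theta$. The operator $P$ has order $2s$ and inverse $K*$. Away from the origin its kernel is smooth and, with all derivatives, $O(e^{-b|t|})$. The function $\Theta(i\xi)$ is positive and strictly increasing in $|\xi|$.

For $\lambda,\varrho>0$ let
\[
k_{\lambda,\lambda+2\varrho}(t)=\frac{2^{1-\varrho}}{\Gamma(\varrho)}\,e^{-\lambda t}(1-e^{-2t})^{\varrho-1}1_{\{t>0\}}.
\]
Its Laplace transform is $2^{-\varrho}\Gamma(\frac{\lambda+z}2)/\Gamma(\frac{\lambda+z}2+\varrho)$. Hence $k_{\lambda,\lambda'}*k_{\lambda',\lambda''}=k_{\lambda,\lambda''}$, and
\[
K=K_{a,b},\qquad\text{where } K_{\lambda,\lambda'}=k_{\lambda,\lambda'}*\check k_{\lambda,\lambda'}\text{ and }\check k(t)=k(-t).
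\]
We write $e_\lambda=k_{\lambda,\lambda+2}=e^{-\lambda t}1_{\{t>0\}}$. Since $s\geq1$, the kernel $K$ is even, positive, log-concave and comparable to $e^{-a|t|}$. It contains the factors $e_a$ and $\check e_a$, so $|K'|\le aK$. Thus positive solutions of \eqref{line} satisfy
\begin{equation}\label{grad}
|v'|<av .
\end{equation}

\subsection{Integrability estimates}

\begin{lemma}\label{Lint}
Let $g$ satisfy \eqref{g1} and let $u$ be a positive solution of \eqref{pde}. Then $u=\mathcal R*(|x|^{-b}g(|x|^au))$, where $\mathcal R=c_{n,s}|x|^{-2a}$ is the Riesz kernel.
\end{lemma}

\begin{proof}
Let $\bar v(t)$ and $\bar f(t)$ be the means of $|x|^au$ and $g(|x|^au)$ over $\{|x|=e^t\}$. Then $P\bar v=\bar f$ and $\bar v^q\le C(1+\bar f)$.

If $s\notin\N$, then $\int e^{-b|t|}\bar v<\infty$. We test with $\varphi=\cosh(t-t_0)^{-b'}$, where $b<b'<qb$. This is allowed because $|P\varphi|\le Ce^{-b|t-t_0|}$, uniformly for smooth truncations of $\varphi$. If $s\in\N$, we take for $\varphi$ a high power of a cutoff function centered at $t_0$. In both cases $\int\bar f\varphi$ is finite and, by H\"older's inequality,
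\[
\int\bar f\varphi\le\int\bar v\,|P\varphi|\le C\Big(\int\bar v^q\varphi\Big)^{1/q}\le C\Big(1+\int\bar f\varphi\Big)^{1/q}
\]
with $C$ independent of $t_0$. So $\bar f$ and $\bar v$ are uniformly locally integrable, and the Riesz potential in the lemma is finite almost everywhere. In logarithmic coordinates, each spherical harmonic component of its difference with $u$ is tempered and is annihilated by a positive Fourier multiplier. Hence the difference vanishes.
\end{proof}

\subsection{Kelvin transformation and proof of Theorem \ref{T1}}

We follow \cite{FK2}, using the integral form of the method from \cite{CLO}. Fix a unit vector $\mathbf e$ and a point $z\neq0$ with $z\cdot\mathbf e=0$. Put
\[
U(x)=|x|^{-2a}u\Big(z+\frac x{|x|^2}\Big),\qquad\omega(x)=\frac1{|z|\,|x|\,\big|x+z/|z|^2\big|}.
\]
Then $U=\mathcal R*f(\omega,U)$ with $f(\omega,U)=\omega^bg(\omega^{-a}U)$. By \eqref{g1}, $f$ is nondecreasing in $\omega$ and $0<\partial_Uf\le C(\omega^{2s}+U^{p-1})$.

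For $\lambda<0$ let $\Sigma_\lambda=\{x\cdot\mathbf e<\lambda\}$, and let a subscript $\lambda$ denote reflection in $\partial\Sigma_\lambda$. On $\Sigma_\lambda$ we have $\omega<\omega_\lambda$, $\omega\in L^n$, $U\in L^{p+1}$ and
\begin{equation}\label{refl}
(U-U_\lambda)(x)=\int_{\Sigma_\lambda}\big(\mathcal R(x-y)-\mathcal R(x_\lambda-y)\big)\big(f(\omega,U)-f(\omega_\lambda,U_\lambda)\big)\,dy .
\end{equation}
The kernel is positive. Hence
\[
(U-U_\lambda)_+\le C\,\mathcal R*\big[1_{\Sigma_\lambda}(\omega^{2s}+U^{p-1})(U-U_\lambda)_+\big]\qquad\text{on }\Sigma_\lambda.
\]
By the Hardy--Littlewood--Sobolev and H\"older inequalities there is $\eta>0$ such that $\Omega_\lambda=\Sigma_\lambda\cap\{U>U_\lambda\}$ is either a null set or satisfies $\int_{\Omega_\lambda}(\omega^n+U^{p+1})\geq\eta$. In particular, it is null for very negative $\lambda$.

Suppose that the interval of such $\lambda$ ends at $\lambda_0<0$. Then $U\le U_{\lambda_0}$ on $\Sigma_{\lambda_0}$. If this inequality were strict almost everywhere, the integral over $\Omega_\lambda$ would tend to zero as $\lambda\downarrow\lambda_0$, and the interval would extend further. So \eqref{refl} gives $U\equiv U_{\lambda_0}$ and $f(\omega,U)\equiv f(\omega_{\lambda_0},U)$. The first identity implies $u\in L^{p+1}(\R^n)$. The second implies that $t^{-p}g(t)$ is constant on some interval. This contradicts our assumption.

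Thus $U\le U_0$ on $\Sigma_0$. Replacing $\mathbf e$ by $-\mathbf e$ shows that $U$, and hence $u$, is symmetric about $\mathbf e^\perp$. So $u$ is radial, and Lemma \ref{Lint} becomes \eqref{line}. The regularity of $v$ follows from $|K'|\le aK$, and the monotonicity of $u$ is \eqref{grad}. \qed

\section{Analysis of the equation on the line}\label{S3}

From now on $g$ is admissible and $Q(t)=g(t)/t$. This function increases strictly from $\beta$ to $\infty$. By \eqref{grad}, a positive solution of \eqref{line} satisfies $g(e^{-a}v)\le Cv$. Hence all positive solutions are bounded by one constant. Since $v'=K*(g'(v)v')$, they form, together with $0$, a compact set in $C^2_{\rm loc}(\R)$.

Given two positive solutions $v_1,v_2$, put
\begin{equation}\label{secant}
c=\int_0^1g'\big(\theta v_1+(1-\theta)v_2\big)\,d\theta .
\end{equation}
Then $w=v_1-v_2$ solves $w=K*(cw)$, and so does $w=v_1'$ if $v_1=v_2$. We have
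\begin{equation}\label{cbounds}
Q(v_1)\le c\le p\,\frac{g(v_1)+g(v_2)}{v_1+v_2}.
\end{equation}
The first bound holds because $Q$ increases. The second holds because $|\ln(g(v_1)/g(v_2))|\le p|\ln(v_1/v_2)|$ and $\tanh(px)\le p\tanh x$ for $x\geq0$. Under \eqref{g2}, the estimate \eqref{grad} also gives
\begin{equation}\label{cprime}
|c'|\le(p-1)ac=2sc .
\end{equation}

\begin{proposition}\label{Pkey}
Let $c$ be given by \eqref{secant} with $\inf v_1>0$. If $w$ is a bounded solution of $w=K*(cw)$ and $w(t_0)=w'(t_0)=0$ for some $t_0$, then $w\equiv0$.
\end{proposition}

For $s=1$ this is uniqueness for the initial value problem. For integers $s\geq2$ it is a case of \cite[Proposition 3.3]{K}, which asserts the same for every bounded, continuous, positive $c$. For $s\notin\N$ it follows from Proposition \ref{PA} in the range \eqref{range}, and from Proposition \ref{PB} and Lemma \ref{LM} outside it.

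We apply Proposition \ref{Pkey} to the difference of two solutions, one of which may be a reflection of the other, and to $v'$.

\begin{corollary}\label{Csym}
Let $v$ be a solution with $\inf v>0$. Any positive solution with the same value and derivative at some point equals $v$. Moreover, $v$ is even about each of its critical points, and these are nondegenerate unless $v$ is constant.
\end{corollary}

\subsection{Proof of parts (i) and (ii) of Theorem \ref{T2}}

The following observation is \cite[Lemma 2.4]{K} in the polyharmonic case.

\begin{lemma}\label{Lsign}
If $v$ is a positive solution and $v-\eps_0$ does not change sign, then $v\equiv\eps_0$.
\end{lemma}

\begin{proof}
Let $\zeta_R=\zeta(\cdot/R)$ with a cutoff function $\zeta$. Since $K$ is even and $\int K=1/B$,
\[
\int(g(v)-Bv)\,K*\zeta_R=\int v\,(\zeta_R-BK*\zeta_R)=O(R^{-1}).
\]
As $g(v)-Bv$ has one sign, it vanishes.
\end{proof}

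This proves (i). Now let $v$ be nonconstant with $\inf v>0$. If $v$ had at most one critical point, it would have limits at $\pm\infty$. Both would equal $\eps_0$, and $v-\eps_0$ would have one sign, contradicting Lemma \ref{Lsign}. So $v$ has two consecutive critical points. By Corollary \ref{Csym}, $v$ is periodic, has the shape described in (ii), and is determined by its minimum.

It remains to prove existence. We regard \eqref{line} as a compact fixed point problem for even, positive, continuous functions of period $L$, rescaled to period one, with $L$ as a parameter. The linearization at $\eps_0$ has the eigenvalues $g'(\eps_0)/\Theta(2\pi ij/L)$, $j\geq0$. Since $g'(\eps_0)>B$, there is $L_0>0$ such that $1$ is an eigenvalue exactly for $L=jL_0$, $j\geq1$. The Leray--Schauder index changes at $L_0$. Consider the component through $(L_0,\eps_0)$ of the closure of the set of nonconstant solutions. By Rabinowitz's theorem \cite{R}, \cite[Section II.3]{Ki}, it is noncompact or contains a point $(jL_0,\eps_0)$ with $j\geq2$.

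By Corollary \ref{Csym} the number of critical points per period is locally constant on nonconstant solutions. Near $(jL_0,\eps_0)$ it equals $2j$. So it equals $2$ along the component, and the component is noncompact.

Suppose that $\min v$ is bounded away from zero on the component. Since $v'$ has mean zero, $\Theta(2\pi i/L)\le\sup g'(v)$, so $L$ is bounded away from zero. Hence $L\to\infty$ along a sequence. Any limit of the solutions centered at their maxima or minima is then monotone on each half-line and tends to $\eps_0$. By Lemma \ref{Lsign} it is constant, so $v\to\eps_0$ uniformly. Then $v'/\|v'\|_\infty$, centered at its maximum, converges along a subsequence to a nonzero bounded solution of $w=g'(\eps_0)K*w$. This is a sinusoid, whereas the zeros of $v'$ are $L/2$ apart, a contradiction. By connectedness, $\min v$ takes all values in $(0,\eps_0)$. \qed

\subsection{Existence and decay of homoclinic solutions}

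The curves $(v_\eps,v_\eps')$, $0<\eps<\eps_0$, are disjoint Jordan curves around $(\eps_0,0)$. Hence $\max v_\eps$ increases as $\eps\downarrow0$, and by \eqref{grad} the period tends to infinity. A limit of the $v_\eps$, centered at their maxima, is a symmetric-decreasing solution $v_0$ with $v_0(0)>\eps_0$. By Lemma \ref{Lsign} it tends to $0$ at infinity.

Let $v$ be any positive solution with $\inf v=0$. By Corollary \ref{Csym}, $(v,v')$ stays outside all these curves, and $v$ has no critical value in $(0,\eps_0]$. We cannot have $v\geq\eps_0$ on a half-line, because then $(v,v')\to(\eps_0,0)$ by compactness and Lemma \ref{Lsign}. So $\{v<\eps_0\}$ consists of two half-lines on which $v$ is monotone. Therefore $v\to0$ at $\pm\infty$.

Given $0<\mu'<\mu$, choose $\beta<\beta'<\Theta(\mu')$. Then $v\le\beta'K*v+K*f$ with $f$ bounded and compactly supported. Since $\beta'\int Ke^{\mu't}<1$, iteration gives $v=O(e^{-\mu'|t|})$.

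Next, $v=K_\beta*(g(v)-\beta v)$, where $K_\beta$ has Laplace transform $1/(\Theta-\beta)$. In the strip $|\re z|\le\mu$ the only poles of this function are the simple poles $\pm\mu$, since $K>0$. Shifting the contour shows that $e^{\mu|t|}K_\beta(t)$ has a positive limit. As $g(v)-\beta v>0$, dominated convergence gives the last assertion of (iii).

\subsection{Uniqueness of the homoclinic solution}

Let $v_1,v_2$ be positive solutions with infimum zero, and suppose that $w_h=v_1(\cdot-h)-v_2\not\equiv0$ for all $h\in\R$. Let $c_h$ be the corresponding function \eqref{secant}. Let $T_h=\sqrt{c_h}\,K\sqrt{c_h}$ on $L^2(\R)$, and let $\lambda_1\geq\lambda_2\geq\lambda_3$ be its largest min-max values. They are continuous in $h$, and the essential spectrum lies in $[0,\beta/B]$.

The function $\sqrt{c_h}\,w_h$ is an eigenfunction with eigenvalue $1$. It changes sign, because
\[
\int v_1(\cdot-h)\,v_2\,\big(Q(v_1(\cdot-h))-Q(v_2)\big)=0 .
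\]
By the Perron--Frobenius theorem, $\lambda_1>\lambda_2\geq1$.

We now use the classical argument of Gantmacher and Krein. Since $K$ is log-concave, the kernel of $T_h\wedge T_h$ on $\{t_1<t_2\}$ is nonnegative. It is continuous and positive on the diagonal, hence irreducible. So the top eigenvalue $\lambda_1\lambda_2$ is simple with a positive eigenfunction. It follows that $\lambda_2>\lambda_3$ and that the quotient of the first two eigenfunctions of $T_h$ is monotone. Therefore $\{h:\lambda_2=1\}=\{h:\lambda_3<1\}$ is closed and open.

This set is not empty. As $h\to\infty$, the operator $K^{1/2}c_hK^{1/2}$ differs by $o(1)$ from $\beta K+C_1^h+C_2$. Here $C_i=K^{1/2}(Q(v_i)-\beta)K^{1/2}$ is compact and $C_1^h$ is the translate of $C_1$. Thus its eigenfunctions with eigenvalue $\geq1$ converge, along subsequences, to sums of translated eigenfunctions of $\beta K+C_1$ and $\beta K+C_2$ with eigenvalue $\geq1$. Each of these two operators has only one such eigenfunction, since $v_i>0$. Hence $\lambda_3<1$ for large $h$.

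So every $w_h$ changes sign exactly once. The sets of $h$ for which it passes from $-$ to $+$ and from $+$ to $-$ are open, disjoint and cover $\R$. The first contains all large $h$ and the second all very negative $h$. This contradiction completes the proof of Theorem \ref{T2}. \qed

\section{A multiplier argument}\label{S4}

\begin{proposition}\label{PA}
Let $s>1$ satisfy \eqref{range}, and let $c\geq0$ be bounded with $|c'|\le2sc$. If $w$ is a bounded solution of $Pw=cw$ and $w(0)=w'(0)=0$, then $w\equiv0$.
\end{proposition}

\subsection{The phase of the symbol}

We choose $\gamma=a+\delta$ as follows. If $s\le3$ or $a\le2$, then $\delta=1$. Otherwise, if $a<3$, then $\gamma=3$. In the remaining case $n\le28$, and we take $\delta>0$ small. In all cases $0<\delta\le1$, $\gamma>1$ and $\gamma+\delta\geq2$. Put $\ell_0=2s+2\gamma-2-\delta$, so that $s\le\ell_0<2s\gamma$.

\begin{lemma}\label{Lphase}
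For $\ell_0\le\ell\le2s\gamma$ and $\xi\in\R$ we have $\re[(\ell-i\xi)\Theta(\gamma+i\xi)]<0$. For $\ell=\ell_0$ the left side is bounded away from zero. Moreover, $\xi\partial_\xi\ln\Theta(i\xi)\le2s$.
\end{lemma}

\begin{proof}
Since $\Theta(\gamma)<0$, we may fix $\xi>0$. Let $\vartheta(x)=\operatorname{Im}\ln\Gamma(\frac{x+i\xi}2)$. Then
\[
\vartheta(x+2)-\vartheta(x)=\frac\pi2-\arctan\frac x\xi,\qquad\vartheta'(x)=\sum_{j\geq0}\frac{\xi}{(x+2j)^2+\xi^2}.
\]
In particular, $\vartheta$ is increasing, and it is concave on $\R_+$. Comparing the series for $\vartheta''$ term by term with a telescoping sum gives
\begin{equation}\label{tele}
\frac\xi{(x-1)^2+\xi^2+1}\le-2\vartheta''(x)\le\frac\xi{(x-1)^2+\xi^2-1},
\end{equation}
the first inequality for $x\geq0$ and the second for $x\geq2$. The second one yields
\[
\tfrac12\xi\partial_\xi\ln\Theta(i\xi)=\xi\big(\vartheta'(a)-\vartheta'(b)\big)\le\frac{\xi^2}{a^2+\xi^2}+\frac{b-a-2}2\le s.
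\]

The argument of $\Theta(\gamma+i\xi)$ is $-\Phi$, where
\[
\Phi=\vartheta(2s-\delta)+\vartheta(2\gamma-\delta)-\vartheta(-\delta)-\vartheta(2s+2\gamma-\delta).
\]
The real part in the lemma equals $-|\ell-i\xi||\Theta(\gamma+i\xi)|\sin(\Phi-\arctan(\ell/\xi))$, and $\Phi\to0$ as $\xi\to\infty$. So both remaining claims follow from
\begin{equation}\label{phase}
\arctan(2s\gamma/\xi)<\Phi<\pi+\arctan(\ell_0/\xi).
\end{equation}

For the lower bound we vary $s$ with $\gamma$ and $\delta$ fixed. At $s=1$ we have $\Phi=\arctan\frac{2\gamma-\delta}\xi+\arctan\frac\delta\xi>\arctan\frac{2\gamma}\xi$. For $s\geq1$ put $y=2s+\gamma-\delta-1\geq\gamma$. By \eqref{tele} and Jensen's inequality,
\[
\partial_s\Phi=-2\int_0^{2\gamma}\vartheta''(2s-\delta+x)\,dx\geq\frac{2\gamma\xi}{y^2+\gamma^2/3+1+\xi^2}\geq\partial_s\arctan\frac{2s\gamma}\xi .
\]
In the last step we used $2s\gamma\geq y+\gamma+\delta-1\geq y+\max\{1,\gamma/2\}$.

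For the upper bound, write $\Phi=\arctan(\ell_0/\xi)+\arctan(\delta/\xi)+\Phi_1$ with
\[
\Phi_1=\vartheta(2s-\delta)+\vartheta(2\gamma-\delta)-\vartheta(2-\delta)-\vartheta(\ell_0).
\]
If $\min\{s,\gamma\}\le3$, then $\Phi_1\le\vartheta(6-\delta)-\vartheta(2-\delta)<\pi-\arctan(\delta/\xi)$, as required.

Otherwise $n\le28$. At $\delta=0$, concavity gives
\[
\Phi_1\le2\vartheta(14)-\vartheta(2)-\vartheta(26)=\sum_{j=1}^6\Big(\arctan\frac{26-2j}\xi-\arctan\frac{2j}\xi\Big)\le\sum_{j=1}^6\arcsin\frac{13-2j}{13}<3.05 .
\]
Since $\vartheta'\le2\min\{1,\xi\}$ on $[1,\infty)$, we get $\Phi_1\le\min\{3.05+8\delta,C\xi\}$. For small $\delta$ this implies \eqref{phase} for all $\xi>0$.
\end{proof}

\subsection{Proof of Proposition \ref{PA}}

\emph{Step 1.} Let $L=P-c$. For real $z\in H^{2s}(\R)$, Plancherel's theorem gives
\begin{equation}\label{mult}
\int(z'+\ell z)\,e^{-\gamma t}P(e^{\gamma t}z)=\frac1{2\pi}\int\re[(\ell-i\xi)\Theta(\gamma+i\xi)]\,|\hat z|^2 .
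\end{equation}
Moreover, $\int(z'+\ell_0z)cz=\int(\ell_0c-c'/2)z^2\geq0$. With $L_\gamma=e^{-\gamma t}Le^{\gamma t}$, Lemma \ref{Lphase} therefore gives $\|z\|_2^2\le C\|z\|_{H^1}\|L_\gamma z\|_2$. By ellipticity, $\|z\|_{H^{2s}}\le C\|L_\gamma z\|_2$. The same holds for $\theta c$, uniformly in $\theta\in[0,1]$. By the method of continuity, $P-\theta c:e^{\gamma t}H^{2s}\to e^{\gamma t}L^2$ is invertible. The same is true with $-\gamma$ in place of $\gamma$. Let $G_\pm$ be the two inverses of $L$. They are adjoint to each other.

Consequently $P-\theta c:\cosh(\gamma t)H^{2s}\to\cosh(\gamma t)L^2$ is onto for all $\theta\in[0,1]$. By the stability of the index of semi-Fredholm operators, the dimension of its kernel is independent of $\theta$. For $\theta=0$ the kernel is spanned by $e^{\pm at}$, because $\pm a$ are the only zeros of $\Theta$ in $|\re z|\le\gamma$. So the kernel $\mathcal E$ of $L$ is two-dimensional.

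\emph{Step 2.} Suppose that $w\not\equiv0$. Since $w\in\mathcal E$, the map $\phi\mapsto(\phi(0),\phi'(0))$ from $\mathcal E$ to $\R^2$ is not onto. Hence a nontrivial combination $h$ of the Dirac mass at $0$ and its derivative annihilates $\mathcal E$.

The operator $G_+-G_-$ is antisymmetric and maps test functions into $\mathcal E$. Therefore $\psi:=G_+h=G_-h$. This function satisfies $L\psi=h$ and $e^{\pm\gamma t}\psi\in H^\tau$ for all $\tau<2s-\frac32$. In particular, this holds for some $\tau>\frac12$.

\emph{Step 3.} For a vector field $X$ write $\mathcal L_X\phi=X\phi'+(\frac12-s)X'\phi$. By \eqref{mult} with $\ell=2s\gamma$, the form $\int\mathcal L_X\phi\,P\phi$ is positive definite for $X=-e^{-2\gamma t}$. By reflection the same holds for $X=e^{2\gamma t}$. For $X=-t$ it has the symbol $s\Theta(i\xi)-\frac12\xi\partial_\xi\Theta(i\xi)\geq0$. We choose
\[
X=\sinh(2\gamma t)-2\gamma t
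\]
and take for $\phi$ the mollification $\psi_\eta$ of $\psi$ at scale $\eta$. By Fatou's lemma, $\liminf_{\eta\to0}\int\mathcal L_X\psi_\eta\,P\psi_\eta>0$.

On the other hand, $P\psi_\eta=(c\psi)_\eta+h_\eta$. Since $X=O(t^3)$ and $\psi$ is bounded, $\int h_\eta\,\mathcal L_X\psi_\eta=O(\eta)$. Since $e^{\pm\gamma t}\psi$ and $e^{\pm\gamma t}c\psi$ belong to $H^{1/2}$,
\[
\int(c\psi)_\eta\,\mathcal L_X\psi_\eta\to-\int\big(sX'c+\tfrac12Xc'\big)\psi^2 .
\]
The limit is nonpositive, because $X'\geq|X|$ and $|c'|\le2sc$. This is a contradiction. \qed

\section{Nodal analysis}\label{S5}

In this section $s\notin\N$, $s>3$, $a\geq3$ and $n\geq29$. In particular $b>17$. We write
\[
s=r+3+\sigma,\quad r\in\N_0,\quad0<\sigma<1,\qquad\alpha=a+2r=b-6-2\sigma .
\]
Then $K=k_1*\dots*k_N$ with $N=2r+8$, where the factors are, in this order,
\[
e_a,e_{a+2},\dots,e_{\alpha-2};\quad e_{b-2},\,e_{b-4},\,k_{\alpha+2,b-4},\,e_\alpha;\quad\check e_{b-2},\,\check e_{b-4},\,\check k_{\alpha+2,b-4},\,\check e_\alpha;\quad\check e_{\alpha-2},\dots,\check e_a .
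\]
The outer groups are empty if $r=0$, and we call the two inner groups \emph{blocks}. We call the first $r+4$ steps \emph{forward} and the others \emph{backward}. The steps $e_\lambda$ and $\check e_\lambda$ are \emph{elementary} with \emph{rate} $\lambda$.

For bounded $c\geq0$ put
\[
M_j(t,t')=\int(k_1*\dots*k_j)(t-\tau)\,c(\tau)\,(k_{j+1}*\dots*k_N)(\tau-t')\,d\tau ,
\]
where $M_N(t,t')=K(t-t')c(t')$. Clearly $M_j\le\|c\|_\infty K(0)$. Let $M[c]=\max_{r<j<r+8}\sup M_j$.

\begin{proposition}\label{PB}
Let $c$ be bounded with $\inf c>0$ and $M[c]<\frac34(b-4)$. If $w$ is a bounded solution of $Pw=cw$ and $w(0)=w'(0)=0$, then $w\equiv0$.
\end{proposition}

\subsection{A bound on the potential}

\begin{lemma}\label{LM}
If $c\geq0$ satisfies the upper bound in \eqref{cbounds} for two positive solutions $v_1,v_2$, then $M[c]<\frac34(b-4)$. In particular, this holds for all constants $c\in[0,pB]$.
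\end{lemma}

\begin{proof}
We first show that for $\varrho>3/2$,
\begin{equation}\label{semi}
(\ln K_{a,a+2\varrho})''\geq-\Lambda_\varrho:=-\frac{a(a+2\varrho-2)}{2\varrho-3}.
\end{equation}
The kernel is a multiple of $\int_{-1}^1(\cosh t-x)^{-a}(1-x^2)^{a+\varrho-3/2}dx$, since both are multiples of $e^{-a|t|}\,{}_2F_1(a,1-\varrho;a+\varrho;e^{-2|t|})$. Let $\mathbb E_t$ be the mean with respect to this integrand. As $\partial_t^2\ln(\cosh t-x)\le(1-x)^{-1}$, the left side of \eqref{semi} is at least $-a\,\mathbb E_t(1-x)^{-1}$. Since $(1-x)/(\cosh t-x)$ decreases in $x$, this mean is largest at $t=0$. There it is a quotient of Beta integrals and equals $\Lambda_\varrho/a$.

\emph{The case $s<10$.} By \eqref{semi}, every positive solution satisfies $(\ln v)''\geq-\Lambda_s$. To bound $\sup Q(v)$ we may pass to a limit of translates and assume that $v$ is largest at $0$. Then $g(v(t))\geq g(v(0))e^{-p\Lambda_st^2/2}$ and $K(t)\geq K(0)e^{-\Lambda_st^2/2}$. So \eqref{line} gives $Q(v(0))K(0)\le\sqrt{(p+1)\Lambda_s/2\pi}$. Hence
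\[
M[c]\le\frac b{\sqrt{2\pi}}\Big(\frac{n(b-2)}{a^2(2s-3)}\Big)^{1/2}.
\]
The quotient in parentheses decreases in $n$. For $n=29$ and $3\le s\le10$ its numerator is at most $652.5$. Its denominator is log-concave in $s$, and so is at least $344.25$. Thus $M[c]<b/\sqrt\pi<\frac34(b-4)$.

\emph{The case $s>10$.} Now $r\geq7$ and $b>24$. Let $k=k_{a,\alpha}$ and $m=\int K_{\alpha,b}$. The Cauchy--Schwarz inequality gives
\[
M[c]\le m\sup_x\int c(\tau)\,k(x-\tau)^2d\tau .
\]
By \eqref{cbounds}, $\bar v=v_1+v_2$ satisfies $K*(c\bar v)\le p\bar v$. Suppose that $k(t)k(\tau)\le\rho K(t-\tau)$ for all $t,\tau$. Then $\chi=k(x-\cdot)$ satisfies $\chi\int\chi c\bar v\le\rho p\bar v$. Multiplying by $c\chi$ and integrating, we get $\int c\chi^2\le\rho p$. It remains to estimate $\rho$.

Let $d=r-1$. For $0<t\le\tau$ put $y=e^{-2t}$, $\theta=e^{-2(\tau-t)}$ and $\varphi(y)=(1-y)_+^d(1-\theta y)^d$. Then
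\[
\frac{k(t)k(\tau)}{K_{a,\alpha}(t-\tau)}=\frac{2y^a\varphi(y)}{\int_0^1x^{a-1}\varphi(x)\,dx}.
\]
For fixed $\theta$, let $y$ maximize the right side. Then $-y\varphi'(y)=a\varphi(y)$, and the convexity of $(1-y)(1-\theta y)$ gives $\varphi(xy)\geq\varphi(y)\,(1-\frac ad(x-1))_+^d$. By Stirling's formula with its positive, decreasing remainder,
\[
\int_0^\infty x^{a-1}\Big(1-\frac ad(x-1)\Big)_+^ddx=\frac{(a+d)^{a+d}}{a^ad^d}\,\frac{\Gamma(a)\Gamma(d+1)}{\Gamma(a+d+1)}\geq\frac1a\sqrt{\frac{2\pi ad}{a+d}}.
\]
So $k(t)k(\tau)\le a\sqrt{\frac2\pi(\frac1a+\frac1d)}\,K_{a,\alpha}(t-\tau)$.

The even probability density $K_{\alpha,b}/m$ has variance $2\sum_{j\geq0}((\alpha+2j)^{-2}-(b+2j)^{-2})\le8/\alpha^2$. By \eqref{semi} and Jensen's inequality, $K=K_{a,\alpha}*K_{\alpha,b}\geq me^{-4\Lambda_r/\alpha^2}K_{a,\alpha}$. Altogether,
\[
M[c]\le b\,\sqrt{\frac2\pi\Big(\frac1a+\frac16\Big)}\,\exp\frac{4a}{11(a+14)}.
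\]
On each of the ranges $3\le a\le4$, $4\le a\le14$ and $a\geq14$ we bound the two monotone factors by their endpoint values. This gives the constants $0.612$, $0.618$ and $0.561$. So $M[c]<\frac58b<\frac34(b-4)$.

The last assertion follows by taking $v_1=v_2=\eps_0$.
\end{proof}

\subsection{The cycle of a solution}

Fix a small $\delta_0>0$, and let $\mathcal C$ be the set of all $c$ with $\delta_0\le c\le1/\delta_0$ and $M[c]\le\frac34(b-4)$. This set is convex, translation invariant and weak-$*$ compact. Put $\kappa=b-6\in(\alpha,\alpha+2)$ and
\[
\|\phi\|_t=\sup_\tau e^{-\kappa|t-\tau|}|\phi(\tau)|.
\]
In the rest of the paper, a \emph{solution} is a function $w\not\equiv0$ with $\|w\|_0<\infty$ and $Pw=cw$ for some $c\in\mathcal C$.

Let $S_j$ be the inverse of convolution with $k_j$. For an elementary step it is $\lambda\pm\partial_t$. For the two fractional steps its kernel is $O(e^{-(b-4)|t|})$ at infinity. The \emph{levels} of $w$ are
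\[
y_N=w,\qquad y_{j-1}=S_jy_j,\qquad\text{so that }y_0=cw .
\]
By the zeros of $y_0$ we mean those of $w$.

Let $\zeta\in C_0^\infty$ equal $1$ near the origin. Then
\begin{equation}\label{param}
\phi=(\zeta K)*P\phi+\Psi*\phi ,
\end{equation}
where $\Psi=P((1-\zeta)K)$ is smooth and, with all derivatives, $O(e^{-b|t|})$. For solutions and $1\le j\le N$ we have
\begin{equation}\label{equiv}
\|y_j\|_t+\|y_j'\|_t\le C\|w\|_t\le C'\|y_j\|_t .
\end{equation}
The first inequality follows from \eqref{param}. For the second, choose $\tau$ with $|w(\tau)|\geq\frac12e^{\kappa|t-\tau|}\|w\|_t$. Then $|w|\geq\frac14\|w\|_\tau$ on an interval of fixed length. Testing $cw=S_1\cdots S_jy_j$ with a bump function on this interval gives $\|w\|_\tau\le C\|y_j\|_\tau$, and the claim follows.

In the forward block we use the variable $x=-\frac12e^{-2t}$ and put
\[
F=e^{\alpha t}y_{r+4},\qquad H=e^{(\alpha+2)t}y_{r+3},\qquad G=e^{(b-4)t}y_{r+2}.
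\]
Primes on these three functions denote derivatives in $x$. Then $F'=H$, $G'=e^{(b-2)t}y_{r+1}$ and $G''=e^{bt}y_r$. Moreover, $G\in C^{1,1}_{\rm loc}$, $G=O(|x|^{-1})$ at $-\infty$, and
\[
H(x)=I^\sigma G(x):=\frac1{\Gamma(\sigma)}\int_{-\infty}^x(x-y)^{\sigma-1}G(y)\,dy .
\]
With positive constants $C$, the Marchaud formulas give
\begin{gather}
G(x)=C\int_{-\infty}^x\frac{H(x)-H(y)}{(x-y)^{1+\sigma}}\,dy,\label{M0}\\
H'(x)=C\int_{-\infty}^x\frac{G(x)-G(y)}{(x-y)^{2-\sigma}}\,dy,\qquad
H''(x)=C\int_{-\infty}^x\frac{G(y)-G(x)-G'(x)(y-x)}{(x-y)^{3-\sigma}}\,dy.\label{M1}
\end{gather}
The backward block is described in the same way after the reflection $t\mapsto-t$. We state definitions and arguments for forward steps, and always include their mirror images.

\begin{definition*}
A \emph{labelling} of a solution consists of nondecreasing step functions $\nu_0,\dots,\nu_N:\R\to\Z$, with isolated jumps of size one, such that $\nu_0=\nu_N$ and $(-1)^{\nu_j}y_j\geq0$. Off the jumps we require $\nu_{j-1}-\nu_j\in\{0,1\}$ for forward steps and $\nu_{j-1}-\nu_j\in\{0,-1\}$ for backward steps. The interval $\{\nu_j=i\}$ is the $i$-th \emph{lobe} of $y_j$.

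A solution is \emph{good} if it has a labelling with the following two properties in each block.
\begin{itemize}
\item[(a)] If the $i$-th lobe of $F'$ ends at $x$, then $(-1)^iF(y)\le(-1)^iF(x)$ for all $y<x$.
\item[(b)] If the $i$-th lobe of $G''$ ends at $x$, then $(-1)^iG(y)\le(-1)^iG(x)$ for all $y<x$.
\end{itemize}
\end{definition*}

For example, $\cos(\xi t+\varphi)$ is good for small $\xi>0$. Each step shifts the phase by a small angle, the forward and backward shifts cancel, and the amplitudes of $F$ and $G$ grow exponentially. In (b) the left side is $O(e^{-1/\xi})$ on earlier lobes, relative to the amplitude at $x$, while the right side is of order $\xi$.

\begin{lemma}\label{Lends}
If a solution has a labelling which is constant near $+\infty$, then all levels are $o(e^{at})$ there. They are bounded there unless all labels agree. The same holds at $-\infty$.
\end{lemma}

\begin{proof}
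Suppose that the labels do not all agree. Since $\nu_0=\nu_N$, they differ across some forward step $j$. If this step is elementary, then $e^{\lambda t}|y_j|$ is eventually nonincreasing. If it is fractional, then $H$ and $G$ eventually have opposite signs, so $H=I^\sigma G$ is bounded as $x\uparrow0$. In both cases $y_j$ is bounded near $+\infty$, and by \eqref{equiv} so are all levels.

If the labels agree, consider the backward step $j$ of rate $a$. Then $e^{-at}|y_j|$ is eventually nonincreasing, and $e^{-at}y_{j-1}$ is integrable near $+\infty$. By \eqref{equiv}, all levels and their derivatives are $O(e^{at})$. Hence $y_{j-1}=o(e^{at})$, and \eqref{equiv} gives the claim.
\end{proof}

The next lemma shows that the closed conditions (a) and (b) are equivalent to open ones.

\begin{lemma}\label{Lgood}
The lobes of good solutions have length at least $\delta_0/K(0)$. A solution is good if and only if it has a labelling with the following properties.
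\begin{enumerate}
\item The zeros of $y_j$ are the jumps of $\nu_j$, consecutive levels have no common zero, and the zeros of $H$ are simple.
\item After each zero $x$ of $F'$, the quotient $F/F(x)$ falls below $-1$ before the next zero of $F'$.
\item After each zero $x$ of $G'$, the quotient $G/G(x)$ falls below $-e$ before the next zero of $G'$, and below $-1/e$ before the next zero of $G''$.
\end{enumerate}
If there is no next zero, the word ``before'' imposes no restriction.
\end{lemma}

\begin{proof}
Let $w$ be good. Changing the sign of $w$ if necessary, we may consider a lobe with even label $i$.

\emph{Step 1. The shape of $H'$.} Let $[x_1,x_2]$ be the $i$-th lobe of $G'$. There is $x_0\in[x_1,x_2]$ such that $G''$ has label $i$ on $(x_1,x_0)$ and label $i+1$ on $(x_0,x_2)$. By (b) and the monotonicity of $G$, for $x\in[x_0,x_2]$ we have $G(y)\le G(x)$ for all $y<x$. The same statement for the previous lobe gives $G(y)\geq G(x_1)$ for all $y<x_1$. As $G$ is convex on $[x_1,x_0]$, for $x$ in this interval $G$ lies above its tangent at $x$ on all of $(-\infty,x)$. By \eqref{M1},
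\begin{equation}\label{shape}
H''>0\ \text{ on }[x_1,x_0],\qquad H'>0\ \text{ on }[x_0,x_2],
\end{equation}
except at points to the left of which $G$ vanishes identically.

It follows that no level vanishes on an interval. Suppose that one does. Elementary steps are local and $c>0$, so going backwards along the cycle we find that $H$ vanishes on this interval in one block, say the forward one. By \eqref{shape}, $G$ vanishes on a left half-line. Going backwards again, the function $H$ of the backward block vanishes on this half-line. The mirror image of \eqref{shape} then shows that its function $G$ vanishes identically. So $w\equiv0$, which is excluded.

Moreover, if the labels are constant near $+\infty$, then they agree there. Otherwise they would differ across some backward step $j$. But the levels would be bounded by Lemma \ref{Lends}, so $y_j=k_j*y_{j-1}$ would eventually have the sign of $y_{j-1}$. The same holds at $-\infty$.

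\emph{Step 2. Proof of (1).} Suppose that $H$ has a multiple zero in $[x_1,x_2]$. By \eqref{shape} it is a nondegenerate minimum, and $H>0$ on the rest of this closed lobe. So the label of $H$ is constant near the lobe and equals $i$ or $i-2$. In the first case the label relations force $x_1=-\infty$. Then $G$ is increasing, so $H'>0$ on the lobe by \eqref{M1}, a contradiction. In the second case the lobe has no right end, contrary to Step 1. Hence the zeros of $H$ are simple, and so they are the jumps of its label. At such a zero $x$, an integration by parts in \eqref{M0} gives
\[
G(x)=C\int_{-\infty}^x(x-y)^{-2-\sigma}\big(F(y)-F(x)\big)\,dy,
\]
which is nonzero by (a).

Now let $j$ be an elementary forward step. The function $e^{\lambda t}y_j$ is strictly monotone on each closed lobe of $y_{j-1}$. If this lobe is unbounded to the left, it contains no zero of $y_j$, by Lemma \ref{Lends}. Otherwise it contains a jump of $\nu_j$, which is then the only zero. A common endpoint of two lobes is a strict extremum of $e^{\lambda t}y_j$, so it is not a jump of $\nu_j$. This proves (1).

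\emph{Step 3. Following a lobe around the cycle.} Let $u_j=|y_j|1_{\{\nu_j=i\}}$. We claim that
\begin{equation}\label{tube}
u_j\le k_j*u_{j-1},\qquad1\le j\le N .
\end{equation}
On the $i$-th lobe of $y_j$ we have $y_{j-1}\le u_{j-1}$, by the label relations. For an elementary forward step, we integrate from the left end $z$ of this lobe, using Lemma \ref{Lends} if $z=-\infty$. This even gives $u_j\le k_j*(u_{j-1}1_{\{t>z\}})$.

For the fractional step, let the lobe of $H$ begin at $x_*$. If $x_*=-\infty$, the claim follows from $H=I^\sigma G$. Otherwise, by \eqref{M0}, the fractional derivative of $H1_{\{x>x_*\}}$ at $x>x_*$ equals
\[
G(x)-C\int_{-\infty}^{x_*}(x-y)^{-2-\sigma}\big(F(y)-F(x_*)\big)\,dy .
\]
By (a) this is at most $G(x)$. Applying $I^\sigma$ proves \eqref{tube}.

Since $u_0=cu_N$, composing the inequalities \eqref{tube} gives $u_j(t)\le\int M_j(t,t')u_j(t')\,dt'$. As $u_j\not\equiv0$ and $M_j\le K(0)/\delta_0$, the bound on the length of the lobes follows.

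\emph{Step 4. Proof of (2) and (3).} Let $j=r+4$ or $j=r+2$, with rate $\lambda=\alpha$ or $\lambda=b-4$. Put $Y=e^{\lambda t}y_j$, which is $F$ or $G$, and put $u=u_{j-1}$. Assume that the $i$-th lobe of $y_{j-1}$ has a finite left end, and let $-Y_0<0$ be the value of $Y$ there. Let $z$ be the zero of $Y$ in this lobe. By Step 3,
\begin{equation}\label{width}
\|u\|_\infty\le\tfrac34(b-4)\int_z^\infty u\,dt .
\end{equation}
On the lobe we have $dY=e^{\lambda t}u\,dt$, and hence $Y_0+Y(t)\le\|u\|_\infty e^{\lambda t}/\lambda$. If $Y\le\theta Y_0$ up to the point $t_1$ of the lobe, possibly $t_1=\infty$, then
\begin{equation}\label{log}
\int_z^{t_1}u\,dt=\int_z^{t_1}e^{-\lambda t}\,dY\le\frac{\|u\|_\infty}\lambda\,\ln(1+\theta).
\end{equation}
In each of the following three cases $\int_z^\infty u$ is finite, so $0<\|u\|_\infty<\infty$ by \eqref{width}.

If (2) fails, then \eqref{width} and \eqref{log} give $\alpha\le\frac34(b-4)\ln2$. This is false, since $\alpha>b-8$ and $b>17$. If the first part of (3) fails, they give $1\le\frac34\ln(1+e)$, which is false as well. If the second part fails, we use \eqref{log} with $\theta=1/e$ up to the next zero of $G''$. Beyond this zero $G'=e^{(b-2)t}u$ decreases, so the rest of the integral is at most $\|u\|_\infty/(b-2)$. We obtain
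\[
1\le\tfrac34\big(\ln(1+1/e)+1\big)=\tfrac34\ln(1+e),
\]
the same contradiction.

\emph{Step 5. The converse.} Assume (1)--(3). Successive extrema of $F$ alternate in sign and increase in modulus. Those of $G$ increase at least by the factor $e$. On a first, unbounded lobe of $F'$ or $G'$, the function $F$ or $G$ starts from $0$, by Lemma \ref{Lends}. This gives (a). Finally, suppose that the $i$-th lobe of $G'$ begins at a point where $G=-Y_0$. All earlier values of $G$ are at most $Y_0/e$. By (3), $G$ exceeds this value before the $i$-th lobe of $G''$ ends. This gives (b).
\end{proof}

\subsection{Stability of good solutions}

Let $\mathcal G$ be the set of good solutions with $\|w\|_0=1$, and let $\dist$ refer to the norm $\|\cdot\|_0$. For $\phi\not\equiv0$ with $\|\phi\|_0<\infty$ put
\[
\Delta(\phi)=\sup_t\dist\big(\phi(t+\cdot)/\|\phi\|_t,\ \mathcal G\big).
\]
We call $\phi$ an \emph{$\eta$-solution} if $|P\phi-c\phi|(t)\le\eta\|\phi\|_t$ for almost all $t$ and some $c\in\mathcal C$.

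\begin{lemma}\label{Lstable}
There are $d,\eta_0>0$ and $C$ such that every $\eta_0$-solution with $\Delta(\phi)\le d$ satisfies $\Delta(\phi)<d/2$ and
\begin{equation}\label{harnack}
\|\phi\|_0+\|\phi''\|_0\le C\big(|\phi(0)|+|\phi'(0)|\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{param}, a sequence of solutions which is bounded in $\|\cdot\|_0$ has a subsequence along which the levels $y_j$, $j\geq1$, converge locally uniformly. For $j\geq2$ they converge in $C^1_{\rm loc}$. If the solutions are good and the limit is not zero, then the limit is good. Indeed, the labels converge because the lobes have a minimal length, and (a), (b) are closed conditions.

We claim that there is $R$ such that all good solutions satisfy
\begin{equation}\label{tight}
\|w\|_{t\pm R}\le\tfrac14e^{\kappa R}\|w\|_t .
\end{equation}
Otherwise, choose a point $\tau$ at which the supremum on the left is attained up to a factor $2$. Then $|w(\tau)|\geq\frac18e^{\kappa|\tau-t|}\|w\|_t$, and $|\tau-t|\to\infty$ as $R\to\infty$. Centering at $\tau$ and passing to the limit, we obtain a good solution bounded by $8e^{-\kappa t}$ or by $8e^{\kappa t}$, say the former. Since $\kappa>\alpha$, its function $F$ tends to $0$ as $t\to\infty$. By Lemma \ref{Lgood}(2), $F'$ has no zeros near $+\infty$. Then the labels eventually agree, so $|F|$ eventually increases. This contradiction proves \eqref{tight}.

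By \eqref{tight}, good solutions grow at a uniform exponential rate smaller than $\kappa$. So $\mathcal G$ is compact in $\|\cdot\|_0$. The properties in Lemma \ref{Lgood} persist on a compact interval under the convergence described above. Hence there is $d\le\frac14$ such that every solution within distance $d$ of $\mathcal G$ has these properties on $[-1,1]$. The differences of labels are determined by the signs of the levels, so local labellings fit together. Thus every solution with $\Delta\le d$ is good.

On $\mathcal G$ the quantity $|w(0)|+|w'(0)|$ has a positive minimum, by Lemma \ref{Lgood}(1). By \eqref{param}, $\eta$-solutions with $\eta\le1$ satisfy $\|\phi''\|_0\le C\|\phi\|_0$. After decreasing $d$, interpolation gives \eqref{harnack}.

Finally, suppose that there are $\eta_k$-solutions with $\eta_k\to0$ and $d/2\le\Delta\le d$. They satisfy \eqref{tight} with $\frac12$ in place of $\frac14$. So suitable normalized translates converge in $\|\cdot\|_0$ to a solution $\phi$ with $\|\phi\|_0=1$, $\Delta(\phi)\le d$ and $\dist(\phi,\mathcal G)\geq d/3$. But such a solution is good, a contradiction.
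\end{proof}

\subsection{Proof of Proposition \ref{PB}}

We turn $w$ into an eigenfunction of a nearby self-adjoint operator and then deform that operator to one with constant coefficients.

Fix $c_0>B$ close to $B$. Choose $\delta_0$ so that $c$ and the constants near $c_0$ belong to $\mathcal C$; this is possible by Lemma \ref{LM}. Then choose $0<\eta_1\le\eta_0/3$ so small that the solutions of $P\phi=c'\phi$ which are bounded, with a constant $|c'-c_0|<2\eta_1$, are good sinusoids. Suppose that $w\not\equiv0$.

\emph{Step 1. A self-adjoint perturbation.} For small $\eta>0$ let $\chi=1/\cosh(\eta t)$, $\tilde w=\chi w\in L^2$ and $f=(P-c)\tilde w$. Put $\kappa'=b-5$, $\rho=e^{-2\kappa'|t|}$ and $W=(\rho*\tilde w^2)^{1/2}$. We have
\[
f(t)=\chi(t)\,P\big[(\chi/\chi(t)-1)w\big](t).
\]
The factor $\chi/\chi(t)-1$ vanishes at $t$, and it is $O(\eta e^{|\cdot-t|})$ together with its derivatives. So $|f(t)|$ is bounded by $C\eta\chi(t)$ times the $C^{2s-1/2}$ norm of $w$ with weight $e^{-(b-2)|\cdot-t|}$. By \eqref{param}, this gives $|f|\le C\eta W$ and also $|\tilde w|\le CW$, with $C$ independent of $\eta$.

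Let $\omega=\tilde w/W$, and let $\psi$ be the bounded solution of
\[
-\psi''+4\kappa'^2\psi+4\kappa'\omega^2\psi=4\kappa'\omega f/W .
\]
By the maximum principle, $|\psi|\le C\eta$. The function $A=(f/W-\omega\psi)/W$ satisfies $|A|\le C\eta/W$ and $\psi=\rho*(A\tilde w)$. Consider the symmetric kernel
\[
E(t,\tau)=\rho(t-\tau)\big(A(t)\tilde w(\tau)+\tilde w(t)A(\tau)\big).
\]
It satisfies $E\tilde w=AW^2+\tilde w\psi=f$. Since $W(t)\le e^{\kappa'|t-\tau|}W(\tau)$, we have $|E(t,\tau)|\le C\eta e^{-\kappa'|t-\tau|}$.

Next, let $\Pi$ be the nonnegative operator with quadratic form $\min_{\theta\in\R}\int e^{-t^2}(\phi-\theta\tilde w)^2$. Its kernel is $\R\tilde w$, and $|\Pi\phi(t)|\le C\|\phi\|_t$. Null vectors of $P-c-E-\tau\Pi$ for different $\tau$ are orthogonal with respect to $\Pi$. So for all but countably many $\tau$ the null space is $\R\tilde w$. Taking $\eta$ and such a $\tau$ small, we obtain a bounded symmetric operator $E_1$ with
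\[
|E_1\phi(t)|\le\eta_1\|\phi\|_t,\qquad\ker_{L^2}(P-c-E_1)=\R\tilde w .
\]

\emph{Step 2. Eigenfunctions on long circles.} Let $0\le\zeta_R=\zeta(\cdot/R)\le1$ be a cutoff function. On the circle $\R/L\Z$, with $L\gg R$, consider
\[
\mathcal H_\theta=P-c_0-\theta V,\qquad V=\zeta_R(c-c_0)+\zeta_RE_1\zeta_R,\qquad0\le\theta\le1 .
\]
The cutoff varies slowly, so the periodic potential $c_\theta=c_0+\theta\zeta_R(c-c_0)$ satisfies $M[c_\theta]\le\max\{M[c],M[c_0]\}+O(R^{-1})$. Thus $c_\theta\in\mathcal C$ for large $R$. Every eigenfunction of $\mathcal H_\theta$ with eigenvalue in $(-2\eta_1,2\eta_1)$ is then an $\eta_0$-solution.

Let $\lambda_k(\theta)$ be the eigenvalues of $\mathcal H_\theta$, and let $\pi_k$ be those of $P$, both in increasing order. Given $\eta'>0$, Poincar\'e's inequality shows that $|\langle\phi,V\phi\rangle|\le\eta'\langle\phi,P\phi\rangle$ on a subspace whose codimension $J$ is independent of $L$. By the min-max principle,
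\[
(1-\eta')\pi_{k-J}\le\lambda_k(\theta)+c_0\le(1+\eta')\pi_{k+J}.
\]
On bounded intervals the spacing of the $\pi_k$ is $O(L^{-1})$. Hence, for large $L$, the inequality $|\lambda_k(1)|<\eta_1$ implies $|\lambda_k(\theta)|<2\eta_1$ for all $\theta$.

For such $k$, consider the pairs $(\theta,\pm\phi)$ with $\phi$ a real normalized eigenfunction for $\lambda_k(\theta)$. They form a compact set with connected fibers over $[0,1]$, hence a connected set. The function $\Delta$ is continuous on it and vanishes for $\theta=0$. By Lemma \ref{Lstable} it stays below $d/2$. So all eigenfunctions of $\mathcal H_1$ with eigenvalue in $(-\eta_1,\eta_1)$ satisfy \eqref{harnack}.

\emph{Step 3. Passing to the limit.} Let $h_0$ be a standard mollifier of small width $\tau$, and let $h_1=h_0'$. By \eqref{harnack}, for every $h\in C_0^\infty(\R)$ these eigenfunctions satisfy
\begin{equation}\label{quad}
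\langle h,\phi\rangle^2\le C_h\big(\langle h_0,\phi\rangle^2+\langle h_1,\phi\rangle^2\big),
\end{equation}
with $C_h$ independent of $\tau$, $R$ and $L$. Therefore the spectral measures of $\mathcal H_1$ satisfy $\mu_h\le C_h(\mu_{h_0}+\mu_{h_1})$ on $(-\eta_1,\eta_1)$.

We let $L\to\infty$ and then $R\to\infty$. By strong resolvent convergence, these measures converge weakly to the spectral measures of $P-c-E_1$, so the inequality persists. Evaluating it on the set $\{0\}$ shows that \eqref{quad} holds for $\phi=\tilde w$. Since $\tilde w(0)=\tilde w'(0)=0$, the right side tends to zero as $\tau\to0$. Hence $\tilde w\equiv0$, a contradiction. This completes the proof of Proposition \ref{PB}, and with it that of Proposition \ref{Pkey}. \qed

\end{document}
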